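\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Vector fields and Gibbs stability at a fixed level]{Holomorphic vector fields and sharp bounds for Gibbs stability at a fixed level}
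\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Berman, a non-trivial holomorphic vector field on a manifold with big anti-canonical line bundle forces the log canonical threshold $\gamma_k$ of the Slater determinant divisor to be at most $1$, at every level $k$. We sharpen this to an explicit bound in terms of weights of one-parameter subgroups. On every K\"ahler--Einstein Fano manifold with vector fields the bound is an equality at all large levels. For instance, $\gamma_k(\P^n)=1-n/N_k$, where $N_k$ is the number of points. We also prove a converse at a fixed level: every klt pair satisfies $(1-C_n/N_k)\delta_k\le\gamma_k\le\delta_k$, where $\delta_k$ is the Fujita--Odaka invariant and $C_n$ depends only on the dimension. The order of the error is optimal, and $\delta_k>1$ alone does not imply Gibbs stability at level $k$.
\end{abstract}

\maketitle

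\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $n\ge1$ and $\Delta$ an effective $\Q$-divisor such that $(X,\Delta)$ is klt. A positive integer $k$ is called a \emph{level} if $k(K_X+\Delta)$ is Cartier and
\[
V_k:=H^0(X,-k(K_X+\Delta)),\qquad N_k:=\dim V_k>0 .
\]
A basis $(s_i)$ of $V_k$ gives the Slater determinant $\det(s_i(x_j))$ on $X^{N_k}$. Let $\mathcal D_k$ be $k^{-1}$ times its divisor, and set
\[
\gamma_k:=\lct\Big(X^{N_k},\sum_j\pi_j^*\Delta;\ \mathcal D_k\Big),
\]
where the $\pi_j$ are the projections. The pair is \emph{Gibbs stable at level $k$} if $\gamma_k>1$ \cite{B1}. The main theorem of Berman's paper \cite{B2} states that, when $-(K_X+\Delta)$ is big, Gibbs stability at one level excludes non-trivial holomorphic vector fields tangent to $\Delta$. Here we ask how far a vector field pushes $\gamma_k$ below $1$, and what is needed for a converse.

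Let $G$ be the largest connected linear algebraic subgroup of $\operatorname{Aut}(X,\Delta)$, with Lie algebra $\fg$. If $-(K_X+\Delta)$ is big, then $\fg$ consists of all vector fields tangent to $\Delta$. To a non-trivial one-parameter subgroup $\xi:\C^*\to G$ we attach three numbers.
\begin{itemize}
\item $A(\xi)>0$ is the weight of $\xi$ on the fiber of $-(K_X+\Delta)$ over $\lim_{t\to0}\xi(t)x$, for a general $x\in X$.
\item $\chi_k(\xi)$ is defined by $\det(\xi(t)^*|V_k)=t^{\chi_k(\xi)}$. Up to normalization, it is the quantized Futaki invariant of \cite{ST}.
\item $\rho_k(\xi)\ge0$ is minus the sum of the negative weights of $\xi(t)^*$ on the image of $\fg$ in $\operatorname{End}(V_k)$. We write $\rho(\xi)$ for the same number computed on $\fg$ itself.
\end{itemize}

\begin{thm}\label{thm:main}
Assume that $G$ is non-trivial. Then $\gamma_k\le1$ at every level. More precisely:
\begin{enumerate}
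\item[(i)] For every level $k$ and every $\xi$,
\begin{equation}\label{eq:main}
\gamma_k\le\frac{N_kA(\xi)-\rho_k(\xi)}{N_kA(\xi)+\chi_k(\xi)/k}.
\end{equation}
\item[(ii)] If $G$ is not a torus, there is $c>0$ such that $\gamma_k\le1-c/N_k$ at every level.
\item[(iii)] If $\Delta=0$ and $X$ is a K\"ahler--Einstein Fano manifold, then for every sufficiently large $k$ equality holds in \eqref{eq:main} for some $\xi$.
\end{enumerate}
\end{thm}

The denominator in \eqref{eq:main} is non-negative, and the quotient is read as $+\infty$ if it vanishes. Parts (i) and (ii) also hold for non-effective $\Delta$ and for the non-projective manifolds allowed in \cite{B2} (Remark \ref{rem:moishezon}). In particular, the weaker hypothesis $\gamma_k\ge1$ at a single level already forces $G$ to be a torus acting trivially on $\det V_k$. Part (iii) shows that the bound is optimal, and computes the threshold.

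\begin{cor}\label{cor:Pn}
Let $X$ be a K\"ahler--Einstein Fano manifold with $G$ non-trivial and semisimple. Then, for large $k$,
\[
\gamma_k=1-\frac{1}{N_k}\max_\xi\frac{\rho(\xi)}{A(\xi)}.
\]
In particular, $\gamma_k(\P^n)=1-n/N_k$ for large $k$.
\end{cor}

The absence of vector fields does not suffice for Gibbs stability. There is a stronger necessary condition, in terms of the invariant
\[
\delta_k:=\inf_{(s_i)}\lct\Big(X,\Delta;\ \frac1{kN_k}\sum_i\dv s_i\Big),
\]
where $(s_i)$ runs over the bases of $V_k$. Indeed, Fujita and Odaka \cite{FO} proved that $\gamma_k\le\delta_k$. This inequality, or its analytic counterpart, underlies the third proof in \cite{B2}, since $\delta_k>1$ expresses the coercivity of the quantized Ding functional \cite{RTZ}. Our second result reverses it, with no positivity assumption. Set
\[
r_n:=\binom{2n+1}{n},\qquad k_n:=2(n+2)^2(r_n+1)^2 .
\]

\begin{thm}\label{thm:converse}
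If $k$ is a level with $\gamma_k\le k/k_n$, then
\[
\Big(1-\frac{r_n}{N_k}\Big)\delta_k\le\gamma_k\le\delta_k .
\]
The hypothesis holds as soon as $N_k$ exceeds a constant depending only on $n$. Moreover, at every level $k\ge k_n$,
\[
(1-r_n/N_k)\,\delta_k>1\ \Longrightarrow\ \text{Gibbs stability at level }k\ \Longrightarrow\ \delta_k>1.
\]
\end{thm}

Thus $(1-C_n/N_k)\delta_k\le\gamma_k$ at all levels, for a constant $C_n$. Since $\delta_k(\P^n)=1$, the order $1/N_k$ is optimal and $r_n$ cannot be replaced by a number smaller than $n$. One would like to remove the error altogether from the criterion for Gibbs stability. This is impossible: Example \ref{ex:F1} gives log del Pezzo surfaces with $\gamma_k<1<\delta_k$, for arbitrarily large $k$.

The proofs rest on a description of the valuations on $X^{N_k}$ that compute $\gamma_k$. We show that one of them is obtained by drawing the points independently from a single ``law'' on a degeneration of $X$ (Section \ref{sec:samples}). The gap between $\gamma_k$ and $\delta_k$ then comes from the ways in which this law can move. These are governed by nilpotent vector fields on the special fiber. In Section \ref{sec:special} we show that such a vector field cannot vanish at $r_n$ general points.

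\subsection{Relations to K-stability and to previous work}

The exact values of $\gamma_k$ are known on log Fano curves, by Fujita \cite{F} for $\P^1$ and by Andreasson, Berman and Svensson \cite{ABS} in general. The latter paper also gives higher-dimensional examples of Gibbs stable pairs. The qualitative content of Theorem \ref{thm:main}(i) and (ii) is close to known facts about automorphisms of log Calabi--Yau pairs \cite{Am,Hu}, applied to $X^{N_k}$.

For a Fano variety, $\delta_k$ tends to the stability threshold $\delta$ \cite{BJ}. Hence Theorem \ref{thm:converse} implies $\gamma_k\to\delta$, as predicted in \cite{B1} (see also \cite[14--15]{XZ}). We use this limit below, but it does not decide the questions at a fixed level that are treated here. For instance, it is suggested in \cite[Section 1.1]{B2} that $\gamma_k$ may increase with $k$, in which case Gibbs stability at one level would imply it at all higher levels. Because $N_k$ grows like $k^n$, Theorem \ref{thm:converse} is precise enough to disprove this monotonicity on a smooth cubic surface (Example \ref{ex:cubic}).

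Our language of laws and independent samples is that of stably dominated types \cite{HHM}, and the description of log discrepancies by norms of forms follows Temkin \cite{Te}. The conditioning arguments are modeled on entropy proofs of de Finetti's theorem. The use of the semistable locus in Section \ref{sec:KE} is in the spirit of \cite{ABS}.

Two points are not settled here. We do not know whether $r_n$ can always be replaced by $n$, although it can in the situation of Theorem \ref{thm:main}(iii) (Remark \ref{rem:n}). Also, the lower bound on $k$ in Theorem \ref{thm:main}(iii) is not effective.

\section{Laws over valued fields and their log discrepancies}\label{sec:setup}

\subsection{Setup}

Fix a line bundle $L$ on $X$ and a subspace $V\subset H^0(X,L)$ of dimension $N\ge1$. Write $\det$ for its Slater determinant, $\lambda$ for the log canonical threshold of $\dv(\det)$ on $(X^N,\sum\pi_j^*\Delta)$, and
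\[
\delta(V):=\inf_{(s_i)}\lct\Big(X,\Delta;\frac1N\sum\dv s_i\Big).
\]
For $V=V_k$ we have $\gamma_k=k\lambda$ and $\delta_k=k\delta(V)$.

\subsubsection{Fields and coordinates}

Let $K_0$ be the algebraic closure of $\C(t)$, with a valuation $v$ extending $\ord_{t=0}$. Call an algebraically closed extension $K$ of $K_0$ of finite transcendence degree \emph{admissible} if it carries a $\Q$-valued extension of $v$ whose residue field $\tilde K$ satisfies $\operatorname{trdeg}(\tilde K/\C)=\operatorname{trdeg}(K/K_0)$. This means that $v$ is divisorial on the finitely generated subfields containing $t$. By Abhyankar's inequality, algebraically closed intermediate fields of $K/K_0$ are admissible too. We write $\cO_K$ for the valuation ring and a tilde for reduction. The symbols $K,K',E,B$ denote admissible fields.

For $K\subset E$, \emph{coordinates} of $E/K$ are elements $z_1,\dots,z_d\in\cO_E$ whose residues form a transcendence basis of $\tilde E/\tilde K$. We use two standard facts.
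\begin{enumerate}
\item[(F1)] Every finite subset of $\cO_E$ lies in an \'etale $\cO_K[z]$-algebra $\mathcal B\subset\cO_E$ such that $\mathcal B\otimes\tilde K$ embeds in $\tilde E$. Hence $\partial/\partial z_a$ preserves $\cO_E$ and reduces to $\partial/\partial\tilde z_a$.
\item[(F2)] Every finite-dimensional $K$-subspace of $E$ has an \emph{orthonormal} basis, that is, a basis in $\cO_E$ whose residues are linearly independent over $\tilde K$.
\end{enumerate}
Fact (F1) holds because the residue characteristic is zero and the value group is divisible, so finite extensions of $K(z)$ are unramified. For (F2), descend $\mathcal B$ to a discrete valuation ring. A generalized Wronskian then shows that the unit ball of the subspace is finitely generated.

Extend $v$ to differential forms relative to $K$ by declaring the wedge products of the $dz_a$ orthonormal. Dually, the $\partial/\partial z_a$ are an orthonormal basis of $\Der(E/K)$. By (F1), this does not depend on the coordinates, and $v(df)\ge v(f)$. For $f_1,\dots,f_p\in\cO_E$ we have $v(df_1\wedge\dots\wedge df_p)=0$ if and only if the $\tilde f_i$ are algebraically independent over $\tilde K$.

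\subsubsection{Laws and samples}

A point $x\in X(E)$ which is generic over $K$ embeds the function field $K(X)$ in $E$. The induced valuation $w$ on $K(X)$ is the \emph{law} of $x$ over $K$, and $x$ is a \emph{sample} of $w$. It has a center on $X_{\tilde K}$, and hence one on $X$. For $s\in H^0(X,L)\otimes K$ we define $w(s)=v(s(x))$ using a generator of $L$ at the center on $X$. We write $K\la x\ra$ for the algebraic closure of $K(x)$ in $E$, and likewise for tuples.

For $K\subset K'$, a law $w$ over $K$ has a \emph{base change} to $K'$, again denoted by $w$. It is characterized by the property that orthonormal families remain orthonormal. It is a valuation because $\tilde K$ is algebraically closed. Let $z=(z_1,\dots,z_n)$ in $K(X)$ be coordinates for $w$. A sample $x$ of $w$ has the base-changed law over $K'$ exactly when the residues of the $z_a(x)$ are algebraically independent over $\tilde K'$. In that case $x$ is \emph{independent of $K'$ over $K$}. Samples $y_1,\dots,y_j$ are \emph{independent over $K$} if the residues of all the $z_a(y_b)$ are algebraically independent over $\tilde K$. Such samples exist in a suitable $E$, and the valuation they induce on $K(X^j)$ is unique and symmetric.

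\subsection{The chain rule}

Let $x=(x_1,\dots,x_j)\in X^j(E)$ be generic over $K$. Choose $q$ with $q(K_X+\Delta)$ Cartier. Let $\omega_b$ be a $q$-th root of a local generator of $q(K_X+\Delta)$ at the center of $x_b$, viewed as an $n$-form. Put
\[
A(x|K):=v(x_1^*\omega_1\wedge\dots\wedge x_j^*\omega_j),
\]
computed with forms relative to $K$. For one point with law $w$ we write $A(w)$. Thus $A(w)=w(J)$ if $\omega=J\,dz_1\wedge\dots\wedge dz_n$ in coordinates for $w$.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] $A(x,y|K)=A(x|K)+A(y|K\la x\ra)$.
\item[(b)] If $x$ is generic over $K'\supset K$, then $A(x|K)\le A(x|K')$. For one point, equality holds if and only if $x$ is independent of $K'$ over $K$.
\item[(c)] $A(w)\ge0$, with equality only if the center of $w$ is the generic point of $X_{\tilde K}$. If $s\in H^0(X,L)\otimes\cO_K$ and $(X_{\tilde K},\Delta+c\dv\tilde s)$ is log canonical at the center of $w$, then $c\,w(s)\le A(w)$.
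\item[(d)] If $\lambda<\infty$, then $\lambda\,v(\det(x))\le A(x|K_0)$ for all $x\in X^N(E)$ generic over $K_0$. Equality holds for some $x$ with $A(x|K_0)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), concatenate coordinates. For (b), the difference is $v(\bigwedge_a dz_a)$ computed relative to $K'$, where $z$ are coordinates of $K\la x\ra/K$.

For (c), write $K$ as the algebraic closure of the function field of a smooth variety $T$ over which $s$ is defined, with $v$ proportional to the order along a smooth divisor $T_0$. Then $A(w)$ is the log discrepancy of $w$ with respect to the plt pair $(X\times T,\Delta\times T+X\times T_0)$. This gives the first claim. The second is inversion of adjunction \cite{Ka}, which says here that the pair stays log canonical near the center after adding $c\dv s$.

For (d), apply the same description to $X^N$, with $T=\mathbb A^1$. The product of a log resolution with $\mathbb A^1$ gives the inequality. If $F$ computes $\lambda$, the blow-up of $F\times\{0\}$ gives equality.
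\end{proof}

A configuration for which equality holds in (d) is called \emph{extremal}.

For a law $w$ with independent samples $y_b$, set $\deg w:=v(\det(y_1,\dots,y_N))$. By (F2) and the elementary divisor theorem, $V\otimes\cO_K$ has a basis $(s_i)$ which is orthogonal for $w$. Linearly independent functions have a non-zero determinant at general points, so $\deg w=\sum w(s_i)$. The number $\delta(V)$ is unchanged by extending $\C$ to $\tilde K$, as one sees by spreading out and specializing. Hence (c) gives
\begin{equation}\label{eq:delta}
\delta(V)\deg w\le NA(w).
\end{equation}

\subsection{The defect of a law}

Let $w$ be a law over $K$, with coordinates $z$ and independent samples $y_1,y_2,\dots$. Define $\ell_j=\ell_j(w)$ by
\begin{equation}\label{eq:defect}
A(y_1,\dots,y_j|K_0)=jA(w)-\ell_j .
\end{equation}
Then $\ell_j-\ell_{j-1}=A(w)-A(y_j|K_0\la y_1,\dots,y_{j-1}\ra)$. By Lemma \ref{lem:basic} and symmetry, these increments lie in $[0,A(w)]$ and are non-increasing in $j$.

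Extend each $\partial\in\Der(K/K_0)$ to $K(X)$ by letting it kill $\C(X)$, and put
\[
\theta(\partial):=\sum_a\partial(z_a)\,\partial/\partial z_a .
\]
This vector field describes how $w$ moves in the direction $\partial$.

\begin{lem}\label{lem:minors}
Let $(\partial_l)$ be an orthonormal basis of $\Der(K/K_0)$. Let $\Theta_j$ be the matrix with $nj$ rows whose $l$-th column lists the components of $\theta(\partial_l)$ at $y_1,\dots,y_j$. Then $\ell_j$ is the maximum of $-v$ over all minors of $\Theta_j$, the empty minor $1$ included.
\end{lem}

\begin{proof}
Let $(\alpha_l)$ be the dual basis of $\Omega_{K/K_0}$. Relative to $K_0$, the pull-back of $\omega$ from $X$ is
\[
J\bigwedge_a\Big(dz_a-\sum_l\partial_l(z_a)\,\alpha_l\Big).
\]
Take the wedge product over $y_1,\dots,y_j$ and expand it in the orthonormal family formed by the $\alpha_l$ and the $dz_a(y_b)$.
\end{proof}

\section{Extremal configurations and independent samples}\label{sec:samples}

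In this section $N\ge2$ and $\lambda<1$.

\begin{prop}\label{prop:iid}
There is a law $w$ with $A(w)>0$ whose independent samples $(y_1,\dots,y_N)$ are extremal, and such that $\ell_N(w)=\ell_{N-1}(w)$.
\end{prop}

The proof resamples one point at a time, using the following lemma.

\begin{lem}\label{lem:pair}
Let $x,y$ be two of the points of an extremal configuration, and let $B$ be generated over $K_0$ by the other points. Then $x$ is independent of $B\la y\ra$ over $B$. Moreover, the configuration remains extremal if $(x,y)$ is replaced by two independent samples of the law of $x$ over $B$.
\end{lem}

\begin{proof}
Let $w_x,w_y$ be the laws over $B$. The sections in $V\otimes B$ that vanish at the other points form a two-dimensional space. Choose a $w_x$-orthonormal basis $s_1,s_2$ of it, ordered so that $b:=w_y(s_1)\le w_y(s_2)$. By Lemma \ref{lem:basic}(a) and (d), a pair generic over $B$ completes the other points to an extremal configuration exactly when it minimizes
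\[
\Phi(x,y):=A(x,y|B)-\lambda\,v\big(s_1(x)s_2(y)-s_2(x)s_1(y)\big).
\]
Put $f=s_2(x)/s_1(x)$ and $g=s_2(y)/s_1(y)$. Then $f,g\in\cO_E$. The residue of $f$ is not in $\tilde B$, so it is transcendental over $\tilde B$. Choose coordinates $z=(f,z_2,\dots,z_n)$ of $B\la x\ra/B$ and $z'$ of $B\la y\ra/B$. Since $dg\wedge dz'=0$,
\[
a:=A(x,y|B)-A(w_x)-A(w_y)=v\big(d(f-g)\wedge dz_2\wedge\dots\wedge dz_n\wedge dz'\big)\ge v(f-g)\ge0 .
\]
The determinant in $\Phi$ has valuation $b+v(f-g)$. Therefore
\[
\Phi(x,y)\ge A(w_x)+A(w_y)-\lambda b+(1-\lambda)a .
\]
Two independent samples of $w_x$ have $\Phi\le2A(w_x)$, and two of $w_y$ have $\Phi\le 2A(w_y)-2\lambda b$. The mean of these two values is thus at most $\Phi(x,y)-(1-\lambda)a$. By minimality, $a=0$ and both pairs are minimizers. Now apply Lemma \ref{lem:basic}(a) and (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:iid}]
Take an extremal $x$ with $A(x|K_0)>0$. By Lemma \ref{lem:basic}(a) and (b), some point has positive $A$ over the field generated by the others. We may assume that it is $x_1$. Let $K=K_0\la x_2,\dots,x_N\ra$, let $w$ be the law of $x_1$ over $K$, and let $y_1=x_1,y_2,\dots,y_N$ be independent samples of $w$ over $K$. We prove the following by induction on $j$:
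\begin{quote}
the configuration $(y_1,\dots,y_j,x_{j+1},\dots,x_N)$ is extremal, and $y_1$ has $A$ equal to $A(w)$ over the field generated by its other points.
\end{quote}
The case $j=1$ holds by construction, and the case $j=N$ is the proposition.

Assume the claim for some $j<N$. Put
\[
B=K_0\la y_2,\dots,y_j,x_{j+2},\dots,x_N\ra\subset K'=K\la y_2,\dots,y_j\ra .
\]
Lemma \ref{lem:pair} gives $A(y_1|B)=A(y_1|B\la x_{j+1}\ra)=A(w)$. Hence
\[
A(w)=A(y_1|B)\le A(y_1|B\la y_{j+1}\ra)\le A(y_1|K'\la y_{j+1}\ra)=A(w).
\]
So $y_1$ is independent of $B\la y_{j+1}\ra$ over $B$. The points $y_1$ and $y_{j+1}$ have the same law over $K'$, hence over $B$. By Lemma \ref{lem:pair}, replacing $x_{j+1}$ by $y_{j+1}$ preserves extremality. The last display gives the rest of the claim for $j+1$.
\end{proof}

\section{Vector fields on the special fiber and the proof of Theorem \ref{thm:converse}}\label{sec:special}

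Write $r=r_n$, and let $w$ be the law over $K$ given by Proposition \ref{prop:iid}.

\begin{prop}\label{prop:r}
If $\lambda\le1/k_n$, then $\ell_N(w)=\ell_r(w)\le rA(w)$.
\end{prop}

\subsection{The special fiber}

Fix an affine open set $U\subset X$ containing the center of $w$, on which $L$ and $q(K_X+\Delta)$ are trivialized. Thus $V\subset\cO(U)$. By (F2) and the elementary divisor theorem, we can choose the orthonormal basis $(\partial_l)$ so that
\[
\theta(\partial_l)=c_l\eta_l,\qquad c_l\in K,
\]
where the vector fields $\eta_l$ with $c_l\ne0$ are orthonormal over $K$. Number them so that $v(c_l)<0$ exactly for $l\le e$, and put $\ell=-\sum_{l\le e}v(c_l)$.

By (F1), choose an \'etale $\cO_K[z]$-algebra $\mathcal B$ with fraction field $K(X)$. We may assume that it contains $\cO(U)$, an orthonormal basis of $V\otimes K$, the components of the $\eta_l$, and $(J^q/t^{qA(w)})^{\pm1}$. Its special fiber $Y$ is a smooth affine variety over $\tilde K$. Let $\tilde V\subset\cO(Y)$ be the $N$-dimensional reduction of $V\otimes K$. Let $\fn$ be the span of the vector fields $\tilde\eta_1,\dots,\tilde\eta_e$ on $Y$.

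Let $i\ge0$ be the least integer such that no non-zero element of $\fn$ vanishes at $i$ general points of $Y$. By Lemma \ref{lem:minors}, $\ell_j\le\ell$. Equality holds exactly when the reductions of $\eta_1,\dots,\eta_e$, evaluated at $y_1,\dots,y_j$, are linearly independent. Thus
\begin{equation}\label{eq:i}
\ell_j=\ell\iff j\ge i,\qquad\text{and consequently}\qquad\ell\le iA(w).
\end{equation}
The increments of $\ell_j$ vanish for $j\ge N$, so $\ell_{N-1}=\ell$. Therefore $m:=N-i\ge1$. To prove Proposition \ref{prop:r}, it remains to show that $i\le r$.

Let $K'=K\la y_1,\dots,y_i\ra$, and extend $w,Y,\tilde V,\fn$ to $K'$ and $\tilde K'$. Let $V'\subset V\otimes K'$ consist of the sections vanishing at $y_1,\dots,y_i$. Its reduction $W\subset\tilde V$ is the $m$-dimensional space of functions vanishing at $\tilde y_1,\dots,\tilde y_i$.

Let $w'$ be any law over $K'$, and let $y'$ be a tuple of $m$ independent samples of it. By Lemma \ref{lem:basic},
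\[
\lambda\,v(\det(y_1,\dots,y_i,y'))\le A(y_1,\dots,y_i|K_0)+mA(w').
\]
Equality holds for $w'=w$, by extremality and since $\ell_N=\ell_i$. The determinant on the left is a fixed non-zero multiple of the Slater determinant of $V'$ at $y'$. Subtracting the case $w'=w$, we obtain
\begin{equation}\label{eq:star}
\lambda\sum_{j=1}^mw'(s_j)\le m\,\big(A(w')-A(w)\big)
\end{equation}
for every $w$-orthonormal basis $s_1,\dots,s_m$ of $V'$. Every basis of $W$ lifts to such a basis.

\subsection{Two perturbations of the law}

We first shrink $w$ towards a point of $Y$, and then enlarge it along a vector field in $\fn$.

\begin{lem}\label{lem:shrink}
For every closed point $p\in Y$ we have $\lambda\sum_{a\ge1}\dim(W\cap\fm_p^a)\le nm$.
\end{lem}

\begin{proof}
By Hensel's lemma, Taylor expansion at a lift of $p$ embeds $\mathcal B\otimes\cO_{K'}$ in $\cO_{K'}[[z-z^0]]$. For rational $\epsilon>0$ put
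\[
w'\Big(\sum c_\alpha(z-z^0)^\alpha\Big)=\min_\alpha\big(v(c_\alpha)+\epsilon|\alpha|\big).
\]
This is a law with coordinates $t^{-\epsilon}(z-z^0)$ and with center in $U$. Hence $A(w')=A(w)+n\epsilon$. For small $\epsilon$ we have $w'(s_j)\ge\epsilon\ord_p\tilde s_j$. Apply \eqref{eq:star} to a lift of a basis of $W$ adapted to $\ord_p$.
\end{proof}

\begin{lem}\label{lem:grow}
Every non-zero $\nu\in\fn$ preserves $\tilde V$, is nilpotent on it, and satisfies
\[
\lambda\sum_{j\ge1}\dim\nu^jW\ge m .
\]
\end{lem}

\begin{proof}
Write $\nu=\sum_{l\le e}\tilde a_l\tilde\eta_l$ with $a_l\in\cO_{K'}$. Extend the $\partial_l$ to derivations of $K'$ preserving $\cO_{K'}$, and put $\partial=\sum a_lc_l^{-1}\partial_l$. There is $\epsilon_0>0$ with $v(\partial c)\ge v(c)+\epsilon_0$ for all $c\in K'$.

Extend $\partial$ to $K'(X)$ by letting it kill $\C(X)$. Since $\theta(\partial)=\sum a_l\eta_l$, fact (F1) shows that $\partial$ preserves the valuation ring of $w$ and reduces to $\nu$. It also preserves $V\otimes K'$ and the ring $\mathcal R:=\C(X)\otimes_\C K'$. For $f\in\mathcal R$ we have $w(\partial^jf)\ge j\epsilon_0-O(1)$. So $\nu$ is a locally nilpotent derivation of the reduction $\tilde{\mathcal R}$, and it preserves $\tilde V$. Write $\deg_\nu\tilde f=\max\{j:\nu^j\tilde f\ne0\}$.

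For rational $0<\epsilon<\epsilon_0$ define
\[
w'(f)=\min_{j\ge0}\big(w(\partial^jf)-j\epsilon\big),\qquad f\in\mathcal R .
\]
This is the pull-back of the Gauss valuation with $\tau$ of value $-\epsilon$, under the homomorphism $f\mapsto\sum\partial^jf\,\tau^j/j!$. It is therefore a valuation. It agrees with $v$ on $K'$ and with $w$ on $\C(X)$. If $w(f)=0$, then for small $\epsilon$ the minimum is attained only at $j=\deg_\nu\tilde f$, and
\begin{equation}\label{eq:weps}
w'(f)=-\epsilon\deg_\nu\tilde f .
\end{equation}

The fraction field of $\tilde{\mathcal R}$ is the function field of $Y$. As $\nu\neq0$ is locally nilpotent, there are coordinates $\zeta_1,\dots,\zeta_n\in\mathcal R$ for $w$ with $\nu\tilde\zeta_a=0$ for $a<n$ and $\deg_\nu\tilde\zeta_n=1$. For small $\epsilon$, the elements $\zeta_1,\dots,\zeta_{n-1},t^\epsilon\zeta_n$ have algebraically independent $w'$-residues. Indeed, in the Gauss extension these residues are $\tilde\zeta_1,\dots,\tilde\zeta_{n-1}$ and $\nu(\tilde\zeta_n)$ times a new variable. So $w'$ is a law with these coordinates.

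Let $x_1,\dots,x_n$ be a transcendence basis of $\C(X)$, and put $D=\det(\partial\zeta_a/\partial x_b)\in\mathcal R$. Since $w'=w$ on $\C(X)$,
\[
A(w')-A(w)=w(D)-w'(D)-\epsilon .
\]
By Jacobi's formula, $\partial D/D$ is the divergence of $\sum_a\partial(\zeta_a)\,\partial/\partial\zeta_a$ in the coordinates $\zeta$. Its residue is the derivative of $\nu(\tilde\zeta_n)$ with respect to $\tilde\zeta_n$. This is zero, because $\nu^2\tilde\zeta_n=0$. Applying \eqref{eq:weps} to a normalized multiple of $D$ gives $w'(D)=w(D)$. Thus $A(w')=A(w)-\epsilon$ for small $\epsilon$.

Now \eqref{eq:star} and \eqref{eq:weps} give $\lambda\sum_j\deg_\nu\tilde s_j\ge m$ for every basis $(\tilde s_j)$ of $W$. For a basis adapted to the filtration by the subspaces $W\cap\ker\nu^j$, this sum equals $\sum_{j\ge1}\dim\nu^jW$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:r}}

Suppose that $i>r$. Let $\mathfrak h\subset\fn$ and $W'\subset\tilde V$ be the subspaces of elements vanishing at $\tilde y_1,\dots,\tilde y_{i-1-r}$. Then $W$ has codimension $r+1$ in $W'$.

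By the definition of $i$ and semicontinuity, any $i-1$ points of $Y$ are zeros of some non-zero element of $\fn$. So any $r$ points are zeros of some non-zero element of $\mathfrak h$. Fix $p\in Y$. In \'etale coordinates centered at $p$, the scheme defined by $\fm_p^{n+2}$ is the flat limit, as $\tau\to0$, of the $r$ points $\tau\alpha$ with $\alpha\in\mathbb N^n$ and $|\alpha|\le n+1$. Hence some non-zero $\nu\in\mathfrak h$ vanishes to order at least $n+2$ at $p$. It satisfies
\[
\nu^j\tilde V\subset W'\cap\fm_p^{j(n+1)}\qquad(j\ge1).
\]

Put $d_j=\dim\nu^jW$ and $\Sigma=\sum_{j\ge1}d_j$. By Lemma \ref{lem:grow}, $\Sigma\ge m/\lambda$. Let $h\ge1$ be the largest $j$ with $d_j>0$. We have $\dim(W\cap\fm_p^{j(n+1)})\ge d_j-r-1$. Lemma \ref{lem:shrink} therefore gives
\[
(n+1)\big(\Sigma-(r+1)h\big)\le nm/\lambda\le n\Sigma,
\qquad\text{that is,}\qquad\Sigma\le(n+1)(r+1)h .
\]

On the other hand, take $s\in W$ with $\nu^hs\ne0$. The span of $s,\nu s,\dots,\nu^hs$ has dimension $h+1$ and lies in $W'$, so it meets $W$ in dimension at least $h-r$. The kernel of $\nu^j$ on this span has dimension $j$, for $j\le h$. Hence $d_j\ge h-r-j$, and summing gives $\Sigma\ge h(h-1-2r)/2$.

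The two estimates give $h\le1+2r+2(n+1)(r+1)<2(n+2)(r+1)$. Consequently
\[
1/\lambda\le\Sigma\le(n+1)(r+1)h<k_n,
\]
contrary to the hypothesis. So $i\le r$, and \eqref{eq:i} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:converse}}

We prove the statement for an arbitrary linear system $V$. If $N=1$, then $\lambda=\delta(V)$, so assume that $N\ge2$.

We first recall why $\lambda\le\delta(V)$ \cite{FO}. For a prime divisor $F$ over $X$, the blow-up of $F\times\{0\}$ defines a law $w$ over $K_0$. It extends $\ord_F$, and $A(w)$ is the log discrepancy $A(F)$. By Lemma \ref{lem:basic}(d), $\lambda\sum\ord_F(s_j)\le\lambda\deg w\le NA(F)$ for every basis $(s_j)$.

Now assume that $\lambda\le1/k_n$. We may suppose that $N>r$. For the law $w$ of Proposition \ref{prop:iid}, Proposition \ref{prop:r} and \eqref{eq:delta} give
\[
\lambda\deg w=NA(w)-\ell_N\ge(N-r)A(w)\ge(1-r/N)\,\delta(V)\deg w .
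\]
Since $(N-r)A(w)>0$, we have $\deg w>0$, and the lower bound follows.

Next, take a smooth point outside the support of $\Delta$ and a basis adapted to the order of vanishing there. At most $\binom{n+a-1}{n}$ of its elements vanish to order less than $a$. So $N\ge2\binom{n+a-1}n$ implies $\lambda\le\delta(V)\le2n/a$. Taking $a=2nk_n$ shows that the hypothesis holds when $N$ is large in terms of $n$.

Finally, if $k\ge k_n$ and $\gamma_k\le1$, then the hypothesis holds, and so $(1-r/N_k)\delta_k\le1$.\qed

\section{Vector fields on $X$ and the upper bound}\label{sec:upper}

From now on $V=V_k$ and $N=N_k$. Put $\beta(w):=NA(w)-k^{-1}\deg w$.

\subsection{The action of $G$ on laws}

For $g\in G(K)$ and a sample $y$ of a law $w$ over $K$, let $gw$ be the law of $gy$. For $s\in V_k\otimes K$, the number $kA(w)-w(s)$ is the valuation of the pluricanonical form $y^*(s^{-1})$. Hence
\begin{equation}\label{eq:cov}
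(gw)(s)-kA(gw)=w(g^*s)-kA(w),
\end{equation}
and, taking determinants,
\begin{equation}\label{eq:beta}
\beta(gw)=\beta(w)-k^{-1}v\big(\det(g^*|V_k)\big).
\end{equation}
Elements of $G(\cO_K)$ preserve both $A$ and $\deg$.

If $z$ are coordinates for $w$, then $z\circ g^{-1}$ are coordinates for $gw$. Differentiating them shows that, after transport by $g$,
\begin{equation}\label{eq:theta}
\theta_{gw}(\partial)=\theta_w(\partial)-g^{-1}\partial g .
\end{equation}
Here $g^{-1}\partial g\in\fg\otimes K$ is viewed as a vector field.

Let $w_0$ be the law whose center is the generic point of $X_{\tilde K}$. It has coordinates in $\C(X)$, and $A$, $\deg$ and $\theta$ all vanish for it. By the definition of $A(\xi)$, we have $A(\xi(t)w_0)=A(\xi)$.

\subsection{Proof of Theorem \ref{thm:main}(i) and (ii)}

Choose $K$ and $u\in G(\cO_K)$ such that $K=K_0\la u\ra$ and $\tilde u$ is a generic point of $G$. Put $g=u\,\xi(t)$ and $w=gw_0$. By \eqref{eq:beta},
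\[
A(w)=A(\xi),\qquad k^{-1}\deg w=NA(\xi)+\chi_k(\xi)/k .
\]
Let $(e_l)$ be a basis of $\fg$ with $\xi(t)^*e_l=t^{a_l}e_l$, containing a basis of the kernel of $\fg\to\operatorname{End}(V_k)$. The derivations $\partial_l$ defined by $u^{-1}\partial_lu=e_l$ form an orthonormal basis. By \eqref{eq:theta}, $\theta(\partial_l)=-t^{a_l}e_l$.

Consider those $e_l$ that have $a_l<0$ and are not in the kernel. Any non-zero linear combination of them acts on $V_k$ as a non-zero nilpotent operator. If it vanished at $N$ general points, it would be diagonal in the basis of $V_k^*$ given by evaluation at these points, which is impossible. So these $e_l$ remain linearly independent when evaluated at $N$ general points. Lemma \ref{lem:minors} gives $\ell_N(w)\ge\rho_k(\xi)$. Now (i) follows from Lemma \ref{lem:basic}(d) and \eqref{eq:defect}.

If $G$ is not a torus, it contains an additive subgroup, generated by some $\eta\in\fg$. Let $K=K_0\la u\ra$, where $u$ is a single coordinate, and put $w=\exp(u\eta/t)\,w_0$. The law $w$ does not depend on $k$, and $\beta(w)=0$ by \eqref{eq:beta}. Since $\theta(\partial/\partial u)=-\eta/t$, we have $\ell_N(w)=1$. In particular $A(w)>0$. Thus $\gamma_kNA(w)\le NA(w)-1$, which is (ii) with $c=1/A(w)$.

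If $G$ is a non-trivial torus, replace $\xi$ by $\xi^{-1}$ if necessary, so that $\chi_k(\xi)\ge0$. Then (i) gives $\gamma_k\le1$.\qed

\begin{rem}\label{rem:moishezon}
This argument does not use inversion of adjunction, so $\Delta$ need not be effective. A compact complex manifold $X$ with big $-K_X$ is Moishezon. It has an equivariant projective resolution $\pi:X'\to X$, and we may apply the argument to $(X',\Delta')$, where $K_{X'}+\Delta'=\pi^*K_X$. This changes neither $V_k$ nor $\gamma_k$. Thus Theorem \ref{thm:main} contains \cite[Theorem 1.1]{B2}.
\end{rem}

\section{The case of equality on K\"ahler--Einstein manifolds}\label{sec:KE}

Let $X$ be a K\"ahler--Einstein Fano manifold, with $\Delta=0$ and $G$ non-trivial. By Matsushima's theorem, $G$ is reductive. Fix $m$ such that $-mK_X$ is very ample, and put $R=H^0(X,-mK_X)$ and $p=\dim R$. For each $\xi$, some eigenvector in $R$ does not vanish at $\lim_{t\to0}\xi(t)x$, where $x$ is general. So $-mA(\xi)$ is a weight of $\xi(t)^*$ on $R$, and so is $mA(\xi^{-1})$.

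For a prime divisor $F$ over $X$, let $S_k(F)$ be the maximum of $(kN_k)^{-1}\sum\ord_F(s_i)$ over the bases of $V_k$, and let $S(F)=\lim S_k(F)$. We use the following results of Blum and Jonsson \cite{BJ}. The convergence $S_k\to S$ satisfies $S_k\le(1+o(1))S$ uniformly in $F$. Moreover, $\delta_k\to\delta$, and $\delta\ge1$ because $X$ is K-semistable.

\subsection{Laws with semistable center}

Call a subvariety $Z\subset X$, with affine cone $\hat Z\subset R^*$, \emph{semistable} if some non-constant multihomogeneous $G$-invariant polynomial $P$ on $(R^*)^p$ does not vanish identically on $\hat Z^p$. Apply the Hilbert--Mumford criterion \cite{MFK} to a $p$-tuple in $\hat Z$ with the same span as $\hat Z$. It shows that $Z$ is semistable unless a one-parameter subgroup contracts this span to $0$.

\begin{lem}\label{lem:gap}
There is $\epsilon>0$ such that $S(F)\le(1-2\epsilon)A(F)$ for every prime divisor $F$ over $X$ whose center is semistable.
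\end{lem}

\begin{proof}
Let $\phi_0=m^{-1}\log\sum|s_j|^2$, for a basis of $R$ scaled so that $e^{-\phi_0}$ is a probability measure. Let $\mathcal E$ be the Monge--Amp\`ere energy, normalized by $\mathcal E(\phi_0+c)=c$. For a smooth positive probability measure $\mu$ put
\[
\Ent(\mu)=\int\log(\mu/e^{-\phi_0})\,\mu,\qquad E(\mu)=\sup_\phi\Big(\mathcal E(\phi)-\int(\phi-\phi_0)\mu\Big),
\]
where $\phi$ runs over the positively curved metrics on $-K_X$. For the K\"ahler metric with normalized volume form $\mu$, the number $E(\mu)$ is $I-J\le nJ$, and $\mathcal M=\Ent-E$ is the Mabuchi functional \cite{BBEGZ}.

By Darvas and Rubinstein \cite[Theorem 2.4]{DR}, $\mathcal M$ is $G$-invariant and $\mathcal M(\mu)\ge c\inf_{g\in G}E(g_*\mu)-C$ for some $c>0$. Substituting $E=\Ent-\mathcal M$, and putting $2\epsilon=c/(1+c)$, we get
\[
\mathcal M(\mu)\ge2\epsilon\inf_g\Ent(g_*\mu)-C .
\]

Let $P$ witness the semistability of the center of $F$, and let $(d_j)$ be its multidegree. Let $\|P\|$ be the pointwise norm of the corresponding section on $X^p$. By invariance, $|P(\hat x)|\le C\prod\|g\hat x_j\|^{d_j}$ for all $g\in G$. This says that
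\[
\log\|P\|^2(x)\le C+m\sum_jd_j\,(g^*\phi_0-\phi_0)(x_j).
\]
Also $\Ent(g_*\mu)=\Ent(\mu)+\int(g^*\phi_0-\phi_0)\mu$. Hence there are constants $c_P,C_P>0$ such that, for all $\phi$ and $\mu$,
\begin{equation}\label{eq:coercive}
\mathcal E(\phi)-\int(\phi-\phi_0)\mu\le(1-2\epsilon)\Ent(\mu)-c_P\int\log\|P\|^2\,\mu^{\otimes p}+C_P .
\end{equation}
By approximation, this also holds for smooth non-negative probability densities.

Let $\pi:X'\to X$ be a smooth model containing $F$. Take a small polydisc around a general point of $F$, with coordinates $(z_1,z')$ and $F=\{z_1=0\}$. Let $\mu_0$ be a smooth probability density with compact support in the polydisc, away from $F$. Let $\mu_\tau$ be its image under $(z_1,z')\mapsto\pi(e^{-\tau/2}z_1,z')$. The Jacobian of $\pi$ is a unit times $z_1^{A(F)-1}$, so
\[
\Ent(\mu_\tau)=\tau A(F)+O(1).
\]
The rescaled pull-backs of $P$ converge, as $\tau\to\infty$, to a holomorphic function which is not identically zero. So $\int\log\|P\|^2\mu_\tau^{\otimes p}=O(1)$.

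For large $l$, take a basis $(\sigma_j)$ of $V_l$ adapted to $F$, and put
\[
\phi_\tau=l^{-1}\log\sum_je^{\tau\ord_F(\sigma_j)}|\sigma_j|^2 .
\]
Then $\phi_\tau-\phi_0\le O(1)$ on the support of $\mu_\tau$. By \eqref{eq:coercive}, $\lim\mathcal E(\phi_\tau)/\tau\le(1-2\epsilon)A(F)$. This slope is the barycenter of the Duistermaat--Heckman measure of the test configuration generated by the $F$-adic filtration of $V_l$ \cite{BHJ}. By Fujita approximation \cite[Section 5]{BJ}, it tends to $S(F)$ as $l\to\infty$.
\end{proof}

\begin{lem}\label{lem:slice}
For all large $k$, every law $w$ over $K$ can be written as $w=gw'$ with $g\in G(K)$ and $\beta(w')\ge\epsilon NA(w')$.
\end{lem}

\begin{proof}
Let $\Lambda_w\subset R^*\otimes K$ be the lattice dual to the unit ball of $w$ in $R\otimes K$. A $w$-orthogonal basis of $R\otimes\cO_K$ shows that $\Lambda_w\subset R^*\otimes\cO_K$. It also shows that the image of $\Lambda_w$ in $R^*\otimes\tilde K$ is the span of the cone over the center of $w$. By \eqref{eq:cov}, $\Lambda_{gw}$ is a scalar multiple of $g\Lambda_w$.

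A basis of $\Lambda_w$ defines a point of $\P((R^*)^p)(K)$. This point is semistable, since every non-trivial one-parameter subgroup has weights of both signs on $R$. By semistable reduction in geometric invariant theory, there is $g\in G(K)$ such that its translate by $g^{-1}$ has semistable reduction. The center $Z$ of $w'=g^{-1}w$ is then semistable, because the span of $\hat Z$ contains the entries of this reduction.

A subvariety containing a semistable one is semistable. So for large $k$, Lemma \ref{lem:gap} gives $S_k(F)\le(1-\epsilon)A(F)$ whenever the center of $F$ contains a semistable subvariety. Equivalently, for every basis $(s_j)$ of $V_k$, the divisor $((1-\epsilon)kN)^{-1}\sum\dv s_j$ is log canonical at the generic point of each semistable subvariety. By spreading out and specializing, the same holds over $\tilde K$. Lemma \ref{lem:basic}(c) now gives $\deg w'\le(1-\epsilon)kNA(w')$.
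\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(iii)}

Write $\gamma=\gamma_k\le1$ and $r=r_n$, and let $k$ be large. Then $\rho_k=\rho$, and Theorem \ref{thm:converse} shows that $\gamma\to1$ as $k\to\infty$. Let $w$ be the law of Proposition \ref{prop:iid}. By Proposition \ref{prop:r}, $\gamma k^{-1}\deg w=NA(w)-\ell_r(w)$. Equivalently,
\begin{equation}\label{eq:zero}
0=(1-\gamma)NA(w)+\gamma\beta(w)-\ell_r(w).
\end{equation}

Write $w=gw'$ as in Lemma \ref{lem:slice}. By the Cartan--Iwahori decomposition, $g=g_1\xi(t^a)g_2$, with $g_1,g_2\in G(\cO_K)$, a rational $a\ge0$ and a non-trivial $\xi$. Replacing $w'$ by $g_2w'$, we may assume that $g_2=1$. We estimate the three terms in \eqref{eq:zero}.

First, \eqref{eq:beta} gives
\[
\beta(w)\ge\epsilon NA(w')-a\chi_k(\xi)/k .
\]

Second, let $s\in R$ be an eigenvector of weight $-mA(\xi)$. By \eqref{eq:cov} at level $m$,
\[
0\le(\xi(t^a)w')(s)=mA(w)-amA(\xi)+w'(s)-mA(w').
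\]
The divisors of non-zero elements of $R$ have log canonical thresholds bounded away from zero. So Lemma \ref{lem:basic}(c) gives $w'(s)\le CmA(w')$, with $C$ depending only on $X$ and $m$. Hence
\[
A(w)\ge aA(\xi)-CA(w').
\]

Third, we claim that
\[
\ell_r(w)\le a\rho(\xi)+rA(w').
\]
Let $y'_1,\dots,y'_r$ be independent samples of $w'$, and let $z$ be coordinates for $w'$. In the tangent space of $X$ at $y'_b$, let $T'_b$ be the $\cO_E$-lattice spanned by the $\partial/\partial z_j$. Let $T_b$ be the lattice spanned by the $\partial/\partial x_j$, for \'etale coordinates $x_j$ on $X$ at the center of $w'$. By (F1), $T'_b\subset T_b$. The index, measured by the valuation of a determinant, is $A(w')$. By Lemma \ref{lem:minors} and \eqref{eq:theta}, $\ell_r(w)$ is the index of $\bigoplus T'_b$ in the lattice generated by it and by the values of the vector fields $\theta_{w'}(\partial_l)-g^{-1}\partial_lg$.

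The derivation $\partial_l-\theta_{w'}(\partial_l)$ kills $z$, so it preserves the valuation ring of $w'$. Applying it to the $x_j$ shows that $\theta_{w'}(\partial_l)$ takes values in $T_b$. Further, $g^{-1}\partial_lg$ lies in $\xi(t^a)^*(\fg\otimes\cO_K)$. This is contained in a lattice in which $\fg\otimes\cO_K$ has index $a\rho(\xi)$, and $\fg\otimes\cO_K$ takes values in $T_b$. So all the vectors in question lie in a lattice containing $\bigoplus T_b$ with index at most $a\rho(\xi)$. This proves the claim.

Inserting the three estimates in \eqref{eq:zero} gives
\[
0\ge a\Big[NA(\xi)-\rho(\xi)-\gamma\big(NA(\xi)+\chi_k(\xi)/k\big)\Big]+A(w')\Big[\gamma\epsilon N-C(1-\gamma)N-r\Big].
\]
The first bracket is non-negative by part (i). The second is positive for large $k$. Hence $A(w')=0$. Since $A(w)>0$, it follows that $a>0$. So the first bracket vanishes, which is equality in \eqref{eq:main}.\qed

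\begin{proof}[Proof of Corollary \ref{cor:Pn}]
A semisimple group has no non-trivial characters, so $\chi_k=0$. On $\P^n$, let $\xi$ have weights $0=a_0\le a_1\le\dots\le a_n$. Then $A(\xi)=\sum a_j$ and
\[
\rho(\xi)=\sum_{i<j}(a_j-a_i)\le nA(\xi),
\]
with equality for the weights $(0,\dots,0,1)$.
\end{proof}

\begin{rem}\label{rem:n}
For $X$ as in this section and large $k$, we have $\gamma_k\ge(1-n/N_k)\delta_k$. By Theorem \ref{thm:main}(iii) and \eqref{eq:delta}, it suffices to show that $\rho(\xi)\le nA(\xi)$. For the law $u\,\xi(t)w_0$ of Section \ref{sec:upper} we have $\ell=\rho(\xi)$, and $\fn$ lies in the Lie algebra of a maximal unipotent subgroup $H\subset G$. By \eqref{eq:i}, it is enough that $n$ general points have trivial stabilizer in $H$.

The local structure theorem \cite{Kn} gives a parabolic subgroup $P\supset H$, with Levi factor $M$, and an open subset $P_u\times Z$ of $X$ such that $[M,M]$ acts trivially on $Z$. The stabilizer in $H$ of one general point is thus conjugate to $H\cap M$. This unipotent group acts faithfully and linearly on $P_u\cong\operatorname{Lie}P_u$, a space of dimension at most $n$. If it is non-trivial, it fixes a non-zero vector, and so $n-1$ further general points have trivial stabilizer.
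\end{rem}

\section{Examples}

In both examples we bound $\delta_k$ by the method of Abban and Zhuang \cite{AZ}. To estimate a given valuation, it suffices to consider a basis adapted both to that valuation and to an auxiliary divisor.

\begin{example}[$\delta_k>1$ does not imply Gibbs stability at level $k$]\label{ex:F1}
Let $p\ge4$ be an integer prime to $3$, and put $k=(p^2+2)/3$, so that $k\ge p+2$. Let $X$ be the blow-up of $\P^2$ at the origin of $\C^2$, with exceptional curve $C$. Let $D$ be a union of $k-p+1$ general lines, and put
\[
\Delta=(1-p/k)\,C+k^{-1}D .
\]
This is a log del Pezzo pair with $k\Delta$ integral. The space $V_k$ is spanned by the monomials $z_1^az_2^b$ with $2k-p\le a+b\le2k+p-1$. Hence $N=p(4k+1)$. Using $3k=p^2+2$, we find
\[
\sum_{j=-p}^{p-1}j\,(2k+1+j)=-(2k+1)p+\frac{p(2p^2+1)}3=-2p .
\]
So the mean value of $a+b$ is $2k-\epsilon$, where $\epsilon=2p/N\in(0,1)$. The mean value of $a$ is $k-\epsilon/2$.

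The configurations lying on a common fiber of $X\to\P^1$ form a subvariety of codimension $N-1$ in $X^N$. The determinant has multiplicity at least $N(k-\epsilon/2)=Nk-p$ along it. Therefore
\[
\gamma_k\le\frac{k(N-1)}{Nk-p}<1 .
\]

Now take a divisorial valuation, and a fiber $F$ meeting its center. After a linear change of coordinates, $F=\{z_1=0\}$. A basis adapted to both gives a divisor
\[
\frac1{kN}\sum\dv s_i=\Big(1-\frac{\epsilon}{2k}\Big)F+\Gamma .
\]
For fixed $a$, the monomials restrict on $F$ to a complete linear system plus a fixed multiple of $C\cap F$. Their orders of vanishing are $a+b-(2k-p)$ at $C\cap F$, and the vanishing sequence at any other point consists of the numbers $2k+p-1-(a+b)$. So $\Gamma|_F$ has multiplicity at most $(p-\epsilon)/k$ at $C\cap F$, and at most $(p-1+\epsilon)/k$ elsewhere. The divisor $D|_F$ avoids $C$ and has multiplicities at most $2$. Thus all multiplicities of $(\Delta+\Gamma)|_F$ are less than $1$. By inversion of adjunction, $(X,\Delta+(1-\epsilon/2k)F+\Gamma)$ is klt near $F$. The infimum defining $\delta_k$ is attained, so $\delta_k>1$.
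\end{example}

\begin{example}[$\gamma_k$ need not increase with $k$]\label{ex:cubic}
Let $X$ be a smooth cubic surface with an Eckardt point. In affine coordinates centered there, its equation is $zQ(x,y,z)=f(x,y)$, where $Q(0)=1$ and $f$ is a cubic form with distinct roots. Let $F$ be the exceptional curve of the blow-up of this point.

The section $z^cx^ay^b$ has initial form $f^cx^ay^b$. In degree $d\le3k$, these forms span $f^{c_d}\,\C[x,y]_{d-3c_d}$, where $c_d=\max\{0,\lceil(d-k)/2\rceil\}$. The dimensions add up to $N_k=1+3k(k+1)/2$, so these are all the initial forms of $V_k$. Summing the degrees gives
\[
S_k(F)=\frac{4k^2+3k+3}{3k^2+3k+2}.
\]
In degree $d$, the mean order of vanishing of a basis at any point of $F$ is at most $c_d+(d-3c_d)/2\le d/2$. By inversion of adjunction, the divisor of any basis adapted to $F$ has log canonical threshold $2/S_k(F)$ at the Eckardt point.

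Every valuation which is not centered at an Eckardt point has $A/S\ge27/17>3/2$ \cite[Appendix A]{AZ}. Since $S_k\le(1+o(1))S$ uniformly, we get $\delta_k=2/S_k(F)$ for large $k$. Theorem \ref{thm:converse} now gives
\[
\gamma_k=\frac32+\frac{3}{8k}+O(k^{-2}).
\]
So $\gamma_k$ approaches its limit from above.
\end{example}

\begin{thebibliography}{99}
\bibitem{AZ} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022); arXiv:2003.13788.
\bibitem{Am} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem{ABS} R. Andreasson, R. J. Berman, L. Svensson, \emph{Gibbs polystability of Fano manifolds, stability thresholds and symmetry breaking}, arXiv:2511.16173.
\bibitem{B1} R. J. Berman, \emph{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math. 97.1 (2018).
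\bibitem{B2} R. J. Berman, \emph{Measure preserving holomorphic vector fields, invariant anti-canonical divisors and Gibbs stability}, arXiv:2201.03325.
\bibitem{BBEGZ} R. J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020); arXiv:1706.04548.
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem{DR} T. Darvas, Y. A. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. 30 (2017); arXiv:1506.07129.
\bibitem{F} K. Fujita, \emph{On Berman--Gibbs stability and K-stability of $\Q$-Fano varieties}, Compos. Math. 152 (2016).
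\bibitem{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).
\bibitem{HHM} D. Haskell, E. Hrushovski, D. Macpherson, \emph{Stable domination and independence in algebraically closed valued fields}, Cambridge Univ. Press, 2008.
\bibitem{Hu} F. Hu, \emph{The dimension of automorphism groups of algebraic varieties with pseudo-effective log canonical divisors}, arXiv:1611.00875.
\bibitem{Ka} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem{Kn} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994).
\bibitem{MFK} D. Mumford, J. Fogarty, F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.
\bibitem{RTZ} Y. A. Rubinstein, G. Tian, K. Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. 778 (2021); arXiv:2008.08829.
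\bibitem{ST} S. Saito, R. Takahashi, \emph{Stability of anti-canonically balanced metrics}, arXiv:1607.05534.
\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016.
\bibitem{XZ} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.
\end{thebibliography}

\end{document}
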